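\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\eps{\varepsilon}
\def\cP{\mathcal{P}}
\def\cH{\mathcal{H}}
\def\ex{\mathrm{ex}}
\def\tr{\operatorname{tr}}
\def\Pr{\mathbb{P}}
\def\E{\mathbb{E}}

\title{Extremal Exponents up to a Constant Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a bipartite graph $H$ containing a cycle, the deletion method gives $\ex(n,H)=\Omega(n^{1+\sigma})$, where $\sigma=1-1/m_2(H)$. We prove that $\ex(n,H)=O(n^{1+200\sigma})$. Together with a theorem of Alon, Krivelevich and Sudakov, this determines, for every such $H$, both the distance of its extremal exponent from $1$ and its distance from $2$ up to an absolute constant factor.
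\end{abstract}

\section{Introduction}

For a graph $H$, the \emph{extremal number} $\ex(n,H)$ is the maximum size of an $n$-vertex graph with no subgraph isomorphic to $H$. When $H$ is bipartite and contains a cycle, this function lies between $n^{1+\eps}$ and $n^{2-\eps}$ for some $\eps>0$ and all large $n$. The basic problem is to locate the exponent.

Much recent work has asked which exponents can occur. Bukh and Conlon~\cite{BC} realised every rational in $[1,2]$ by a finite family of graphs. Later papers, among them \cite{KKL} and \cite{CJ}, realised various ranges of rationals by single graphs, and an AI-generated proof now covers all of them~\cite{AB,CJJ}. In each of these results, the graph is designed to fit the exponent. Here we go in the other direction and estimate the exponent of a given graph. The exact value is unknown even for $C_8$ and $K_{4,4}$, but we show that an approximate value can always be read off from the \emph{$2$-density}
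\[
m_2(H)=\max\left\{\frac{e(F)-1}{v(F)-2}: F\subseteq H,\ v(F)\geq 3\right\}.
\]
Note that $m_2(H)>1$ if $H$ contains a cycle. Deleting edges from a random graph gives the classical bound $\ex(n,H)=\Omega(n^{2-1/m_2(H)})$ (see~\cite{ESp}). Our main result is a converse.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every bipartite graph $H$ containing a cycle satisfies
\[
\ex(n,H)=O\Big(n^{2-\frac{1}{1+C(m_2(H)-1)}}\Big).
\]
\end{theorem}

Thus, if $\ex(n,H)=n^{2-1/\rho+o(1)}$, then $\rho-1$ lies between $m_2(H)-1$ and $C(m_2(H)-1)$. When $m_2(H)$ is bounded away from $1$, this follows from the theorem of Alon, Krivelevich and Sudakov~\cite{AKS} that $\ex(n,H)=O(n^{2-1/4r})$ for every $r$-degenerate bipartite graph $H$. However, a graph with a cycle has degeneracy at least $2$, so their theorem never gives an exponent below $15/8$. The new content of Theorem~\ref{thm:main} is therefore near one. To state it, let
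\[
\sigma(H)=1-\frac{1}{m_2(H)}=\max\left\{\frac{e(F)-v(F)+1}{e(F)-1}:F\subseteq H,\ e(F)\geq2\right\},
\]
so that the deletion bound reads $\ex(n,H)=\Omega(n^{1+\sigma(H)})$.

\begin{theorem}\label{thm:nearone}
Every bipartite graph $H$ containing a cycle satisfies $\ex(n,H)=O(n^{1+200\sigma(H)})$.
\end{theorem}

As we explain in Section~\ref{sec:concl}, these theorems give approximate forms of the compactness conjecture of Erd\H{o}s and Simonovits~\cite{ES82}, the conjecture of Bukh and Conlon~\cite{BC} on rooted trees and the subdivision conjecture of Kang, Kim and Liu~\cite{KKL}.

The closest earlier work concerns subdivisions. Following a result of Kostochka and Pyber~\cite{KP} on small topological cliques, Jiang and Seiver~\cite{JS} showed that replacing every edge of a graph by a path of even length $p$ gives a graph with extremal number $O(n^{1+16/p})$. Sharp results were later obtained by Conlon, Janzer and Lee~\cite{CJL} and by Janzer~\cite{Jan21}. A general graph with small $\sigma(H)$ also contains long paths of vertices of degree two, but it need not resemble such a subdivision. Its vertices of high degree may be adjacent, and each new path may be attached anywhere on the earlier ones, to an unbounded depth. We know of no previous bound of the right order for such graphs.

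The relevant notion is the following one (cf.~\cite{NOW}). For $p\geq2$, a graph is \emph{$p$-path-degenerate} if each of its non-empty subgraphs $F$ contains either a vertex of degree at most one or a path of length $p$ whose interior vertices all have degree two in $F$. For $p=2$, this is the same as being $2$-degenerate. Our main technical result is an analogue of the Alon--Krivelevich--Sudakov theorem for this notion.

\begin{theorem}\label{thm:path}
If $H$ is bipartite and $p$-path-degenerate, then $\ex(n,H)=O(n^{1+60/p})$.
\end{theorem}

This is best possible apart from the number $60$. Indeed, the graph formed by $t$ internally disjoint paths of length $p$ between two vertices is $p$-path-degenerate, and Conlon~\cite{Con} showed that its extremal number is $\Omega(n^{1+1/p})$ when $t$ is large.

To deduce Theorem~\ref{thm:nearone}, write $\sigma=\sigma(H)$. We may assume that $\sigma<1/200$. Set $p=\lfloor 1/(3\sigma)\rfloor$, so that $60/p\leq200\sigma$. It suffices to find a suitable path of length $p$ in each connected subgraph $F\subseteq H$ with minimum degree at least two. If $F$ is a cycle, then $1\leq\sigma(e(F)-1)$, so $e(F)\geq p+1$ and we are done. Otherwise, suppressing the vertices of degree two leaves a multigraph with $v'$ vertices and $e'\geq3v'/2$ edges, and
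\[
e'/3\leq e'-v'=e(F)-v(F)<\sigma e(F).
\]
Hence, some edge of the multigraph corresponds to a path or cycle in $F$ with more than $1/(3\sigma)\geq p$ edges. Its first $p$ edges form the required path.

Theorem~\ref{thm:main} now follows with $C=3000$. Write $m=m_2(H)$. If $m-1\leq1/400$, then $a=200(m-1)$ satisfies $200\sigma\leq a\leq1/2$, so Theorem~\ref{thm:nearone} gives an exponent of at most $1+a\leq2-1/(1+2a)$. If $m-1>1/400$, then we use that every subgraph of $H$ has average degree less than $2m$. Thus, $H$ is $r$-degenerate with $4r\leq8m\leq1+3000(m-1)$ and we may apply~\cite{AKS}. What remains is to prove Theorem~\ref{thm:path}.

\subsection{An outline of the proof}

Let $\alpha=60/p$ and let $G$ have many more than $n^{1+\alpha}$ edges. We look for a set $X$ of vertices such that any two of them, with the right parity, are joined by many disjoint paths of length $p$ \emph{inside $X$}. Given such a set, $H$ can be embedded greedily.

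After passing to a subgraph, we may assume that $G$ has no smaller dense part. Expansion in such graphs was used to find subdivisions by Tomon~\cite{Tom}. It implies that a random walk of length $i$ is spread over at least about $n^{1-(1+\alpha)^{-i}}$ vertices. If we wait until the deficit is smaller than the degree $n^\alpha$, then we need about $\alpha^{-1}\log(1/\alpha)$ steps, which is too many by a logarithmic factor. Instead, we stop after $\ell\approx10/\alpha$ steps. The graph of pairs joined by a path of length $\ell$ then has density at least $n^{-1/8}$, and dependent random choice gives a set $U$ in which every two vertices have many common neighbours in this auxiliary graph.

The difficulty is that $U$ may be so sparse that a typical vertex of $G$ has no neighbour in it. The paths connecting vertices of $U$ leave $U$, and their interior vertices must also be usable as endpoints later on. Such a vertex may have only one short route back to $U$. Our observation is that it need not take that route. It can continue \emph{away} from $U$, where there are many choices at every step, until it has reached the far end of a path of length $\ell$. From there it can return to $U$ along many different paths.

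To make this work, we need a family of paths starting in $U$ which keeps all of these properties at once. We obtain it by deleting paths in two rounds. The first round may remove a constant proportion of the paths, which would ruin the property given by dependent random choice, so it is carried out before $U$ is chosen. The second round comes afterwards, and we show that it seriously affects very few vertices of $U$.

\section{Proof of Theorem~\ref{thm:path}}

The theorem is trivial for $p\leq60$, so fix $p>60$ and let
\[
\alpha=60/p,\qquad h=\lfloor p/12\rfloor,\qquad \ell=2h,\qquad \eta=(1+\alpha)^{-h}.
\]
Then $0<\alpha<1$ and $\alpha h\geq5(p-11)/p>4$. Since $1+\alpha\geq2^\alpha$, we have
\begin{equation}\label{eq:par}
6\ell\leq p,\qquad 1/\ell<\alpha,\qquad \eta<1/16.
\end{equation}
Fix also an integer $k_0$ with $9k_0^{-\alpha}\leq1/2$ and put $K=4k_0$. Implied constants may depend on $p$. We start with a variant of the regularisation argument of Erd\H{o}s and Simonovits~\cite{ES70}.

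\begin{definition}
An $n$-vertex bipartite graph $G$ is \emph{tame}, with parameter $\Delta\geq n^\alpha$, if it has maximum degree at most $\Delta$, it has at least $\Delta n/K$ edges and every subgraph with $m$ vertices has at most $\Delta(m/n)^\alpha m$ edges.
\end{definition}

\begin{lemma}\label{lem:tame}
For every $n_0$, there is $c$ such that every non-empty graph $G_0$ with $e(G_0)\geq c\,v(G_0)^{1+\alpha}$ has a tame subgraph with at least $n_0$ vertices.
\end{lemma}

\begin{proof}
Let $c=2\max(n_0,k_0)$. Among the bipartite subgraphs of $G_0$, choose $G_1$ to maximise $c_1=e(G_1)/v(G_1)^{1+\alpha}$, and let $n=v(G_1)$. Then $n\geq c_1\geq c/2$. Put $\Delta=2k_0c_1n^\alpha$ and let $B$ be the set of vertices of degree more than $\Delta$ in $G_1$, so that $|B|\leq n/k_0$. Split $V(G_1)$ into $k_0$ parts of size at most $2n/k_0$. Each edge meeting $B$ lies in the union of $B$ and one of the parts. By maximality, the number of such edges is at most
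\[
k_0c_1(3n/k_0)^{1+\alpha}\leq9k_0^{-\alpha}c_1n^{1+\alpha}\leq e(G_1)/2.
\]
Deleting them leaves a graph with maximum degree at most $\Delta$ and at least $c_1n^{1+\alpha}/2=\Delta n/K$ edges. Its subgraphs with $m$ vertices have at most $c_1m^{1+\alpha}\leq\Delta(m/n)^\alpha m$ edges.
\end{proof}

In the next three lemmas, $G$ is a tame graph with $n$ vertices, parameter $\Delta$ and adjacency matrix $A$. We first bound the number of walks between any two vertices. The iteration is modelled on Nash's bound for the heat kernel~\cite{Nash}, and the use of an orientation to bound an eigenvalue goes back to Hayes~\cite{Hay}.

\begin{lemma}\label{lem:walks}
For all vertices $u$ and $v$, $A^\ell(u,v)=O(\Delta^\ell n^{-1+\eta})$.
\end{lemma}

\begin{proof}
Let $P=A/\Delta$ and write $\|\cdot\|$ for the Euclidean norm. We claim that if a vector $g$ is supported on a set $S$ with $|S|\leq s$, then
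\begin{equation}\label{eq:small}
\|Pg\|\leq4(s/n)^{\alpha/2}\|g\|.
\end{equation}
Let $G_S$ consist of the edges meeting $S$ and put $D=4\Delta(s/n)^\alpha$. Consider a subgraph $F$ of $G_S$ with at least one edge, and let $S'=V(F)\cap S$ and $T=V(F)\setminus S$. If $|T|\leq|S'|$, then $F$ has at most $2s$ vertices, so its average degree is at most $2\Delta(2s/n)^\alpha\leq D$. Otherwise, choose $T'\subseteq T$ with $|T'|=|S'|$. The set $S'\cup T'$ spans at most $2|S'|\Delta(2s/n)^\alpha\leq D|T'|$ edges. Since $T$ is independent in $F$, some vertex of $T'$ has degree at most $D$ in $F$.

Hence, every subgraph of $G_S$ has a vertex of degree at most $D$, so $G_S$ can be oriented with all out-degrees at most $D$. Its adjacency matrix is then $B+B^{\mathsf T}$, where $B$ is a $0/1$ matrix with row sums at most $D$ and column sums at most $\Delta$. By the Cauchy--Schwarz inequality, the operator norm of $B$ is at most $\sqrt{D\Delta}$. As $Ag=(B+B^{\mathsf T})g$, this proves \eqref{eq:small}.

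Now fix $u$, let $f_i=P^i\mathbf{1}_u$ and put $\eta_i=(1+\alpha)^{-i}$. We show by induction that $\|f_i\|^2=O(n^{-1+\eta_i})$ for $0\leq i\leq h$, the case $i=0$ being trivial. The entries of $f_i$ are non-negative and sum to at most $1$. Let $s=n^{1-\eta_{i+1}}$ and write $f_i=g+g'$, where $g$ retains the entries larger than $1/s$. Then $g$ is supported on at most $s$ vertices and $\|g'\|^2\leq1/s$. Since $P$ has operator norm at most $1$,
\[
\|f_{i+1}\|\leq4(s/n)^{\alpha/2}\|f_i\|+s^{-1/2}.
\]
But $(s/n)^\alpha n^{-1+\eta_i}=1/s$, so $\|f_{i+1}\|^2=O(1/s)$, as required. Finally,
\[
P^\ell(u,v)=\langle P^h\mathbf{1}_u,P^h\mathbf{1}_v\rangle=O(n^{-1+\eta}).\qedhere
\]
\end{proof}

Let $X_0,X_1,\dots,X_{2\ell}=X_0$ be a uniformly random closed walk of length $2\ell$ in $G$, with indices taken modulo $2\ell$. The number of such walks is $Z=\tr A^{2\ell}$, and $Z\geq(2\Delta/K)^{2\ell}$ because the largest eigenvalue of $A$ is at least the average degree. Let $\mu$ be the distribution of $(X_0,\dots,X_\ell)$. Thus, a walk $x_0\dots x_\ell$ has \emph{weight} $A^\ell(x_0,x_\ell)/Z>0$. We call $x_0$ its \emph{start} and $x_\ell$ its \emph{end}. By Lemma~\ref{lem:walks}, for all $u$ and $w$,
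\begin{equation}\label{eq:pair}
\Pr(X_0=u,\ X_\ell=w)=A^\ell(u,w)^2/Z=O(n^{-2+2\eta}).
\end{equation}
Put $\kappa=K^2n^{1/\ell-\alpha}$ and $\eps=\sqrt\kappa$. Both are $o(1)$ by \eqref{eq:par}.

\begin{definition}
A walk $x_0\dots x_\ell$ is \emph{good} if it is a path and
\begin{align*}
\Pr(X_{i+1}=x_{i+1}\mid X_0=x_0,\dots,X_i=x_i)&\leq\eps&&\text{for all }0\leq i<\ell,\\
\Pr(X_j=x_j\mid X_0=x_0,\ X_\ell=x_\ell)&\leq\eps&&\text{for all }0<j<\ell.
\end{align*}
\end{definition}

The next lemma uses Janzer's idea~\cite{Jan23} of bounding the degenerate closed walks in terms of all closed walks.

\begin{lemma}\label{lem:good}
The good walks have total weight $1-o(1)$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:coll}
\Pr(X_i=X_j)\leq\kappa\qquad\text{whenever }i\not\equiv j\pmod{2\ell}.
\end{equation}
Since $G$ is bipartite, we may assume by rotation that $i=0$ and $j=2r$ with $1\leq r\leq\ell-1$. For each vertex $y$, the spectral theorem shows that $a_t=A^{2t}(y,y)$ is a log-convex sequence. Hence, $a_ra_{\ell-r}\leq a_1a_{\ell-1}\leq\Delta a_{\ell-1}$. Summing over $y$ and applying H\"older's inequality to the eigenvalues, we get
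\[
\Pr(X_0=X_{2r})\leq\frac{\Delta\tr A^{2\ell-2}}{Z}\leq\frac{\Delta n^{1/\ell}}{Z^{1/\ell}}\leq\frac{K^2n^{1/\ell}}{\Delta}\leq\kappa.
\]
In particular, $X_0\dots X_\ell$ is a path with probability $1-o(1)$.

Given $X_0$ and $X_\ell$, the two halves of the closed walk are independent and, after reversing one of them, identically distributed. So, for $0<j<\ell$,
\begin{equation}\label{eq:second}
\E\sum_y\Pr(X_j=y\mid X_0,X_\ell)^2=\Pr(X_j=X_{2\ell-j})\leq\kappa.
\end{equation}
The left-hand side is the mean, under $\mu$, of the conditional probability in the second condition for goodness. By Markov's inequality, that condition fails at $j$ with probability at most $\kappa/\eps=o(1)$.

For the first condition, note that $X_0,\dots,X_i$ all occur among $X_{i+\ell},\dots,X_{i+2\ell}$. By Jensen's inequality,
\[
\E\sum_y\Pr(X_{i+1}=y\mid X_0,\dots,X_i)^2\leq\E\sum_y\Pr(X_{i+1}=y\mid X_{i+\ell},\dots,X_{i+2\ell})^2.
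\]
The conditional probability on the right depends only on $X_i$ and $X_{i+\ell}$. By rotation and the case $j=1$ of \eqref{eq:second}, the right-hand side is at most $\kappa$. Markov's inequality and a union bound complete the proof.
\end{proof}

We now come to the main lemma. Given a family $\cP$ of paths of length $\ell$, we say that $u$ is \emph{linked} to $w$ if some path in $\cP$ has start $u$ and end $w$.

\begin{lemma}\label{lem:system}
Let $N$ be a positive integer and let $n$ be sufficiently large in terms of $p$ and $N$. Then $G$ contains a non-empty family $\cP$ of paths of length $\ell$ with the following properties.
\begin{enumerate}
\item[(a)] If $i<\ell$ and $x_0\dots x_i$ is an initial segment of a path in $\cP$, then there are at least $N$ vertices $y$ for which $x_0\dots x_iy$ is also an initial segment of a path in $\cP$.
\item[(b)] If $u$ is linked to $w$ and $F$ is a set of at most $N$ vertices, then some path in $\cP$ from $u$ to $w$ has no interior vertex in $F$.
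\item[(c)] For each end $w$ of a path in $\cP$, at least $N$ vertices are linked to $w$.
\item[(d)] Any two distinct starts of paths in $\cP$ are linked to at least $N$ common ends.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, implied constants may also depend on $N$. A \emph{class} is either the set of all walks of length $\ell$ with a given initial segment $x_0\dots x_i$, where $0\leq i<\ell$, or the set of all such walks with a given start and end. Each walk lies in $\ell+1$ classes, one of each kind, and all walks in a class have the same start. Let $\delta=1/(4(\ell+1))$.

\medskip
\noindent\emph{The first round of deletions.} Begin with the good walks, which have weight at least $3/4$ by Lemma~\ref{lem:good}. Whenever the remaining walks in a class $Q$ have positive weight less than $\delta\mu(Q)$, delete them. Each class is treated at most once and the weights of all classes sum to $\ell+1$, so we lose weight at most $1/4$. We obtain a family $\cP_0$ of good walks with $\mu(\cP_0)\geq1/2$ such that
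\begin{equation}\label{eq:round1}
\mu(\cP_0\cap Q)\geq\delta\mu(Q)\qquad\text{for every class $Q$ meeting $\cP_0$}.
\end{equation}

\medskip
\noindent\emph{Choosing the starts.} Define a bipartite graph $\Gamma$ between two copies of $V(G)$ by joining $u$ on the left to $w$ on the right if the walks of $\cP_0$ from $u$ to $w$ have weight at least $1/(4n^2)$. The pairs which are not joined carry weight at most $1/4$ in $\cP_0$. So, by \eqref{eq:pair}, $\Gamma$ has $qn^2$ edges for some $q=\Omega(n^{-2\eta})$. Let $m=q\sqrt n$.

We use dependent random choice (see~\cite{FS}). Pick two vertices on the right independently and uniformly at random, and let $U_0$ be their common neighbourhood. By convexity, $\E|U_0|\geq q^2n$. The expected number of pairs in $U_0$ with fewer than $m$ common neighbours is at most $\binom n2(m/n)^2\leq q^2n/2$. Removing a vertex from each such pair, we find a set $U$ with
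\[
|U|\geq q^2n/2=\Omega(n^{1-4\eta})
\]
in which every two vertices have at least $m=\Omega(n^{1/2-2\eta})$ common neighbours in $\Gamma$.

\medskip
\noindent\emph{The second round of deletions.} Begin with the walks of $\cP_0$ whose start is in $U$. At any time, call $u\in U$ \emph{damaged} if there are at least $m/3$ neighbours $w$ of $u$ in $\Gamma$ such that no walk from $u$ to $w$ remains. Apply the following rules, in any order, for as long as one of them deletes something.
\begin{enumerate}
\item[1.] If the remaining walks with end $w$ have fewer than $N$ different starts, delete them.
\item[2.] If the remaining walks in a class $Q$ have weight less than $\delta\mu(\cP_0\cap Q)$, delete them.
\item[3.] If $u$ is damaged, delete the remaining walks with start $u$.
\end{enumerate}
Let $\cP$ be the family left at the end.

\medskip
\noindent\emph{Claim.} Only $o(|U|)$ vertices ever become damaged.

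\medskip
\noindent\emph{Proof of Claim.} Rule 1 is applied at most once to each $w$. By \eqref{eq:pair}, the total weight that it deletes is therefore $O(n^{-1+2\eta})$.

Suppose that $u$ becomes damaged and consider the first moment at which it is. Let $W$ be the weight of the walks with start $u$ that have been deleted by then. By the definition of $\Gamma$,
\[
W\geq\frac m3\cdot\frac1{4n^2}.
\]
None of these walks was deleted by Rule 3. When Rule 2 is applied to a class $Q$ with start $u$, it deletes weight less than $\delta\mu(\cP_0\cap Q)$, and afterwards all of $\cP_0\cap Q$ has been deleted. Each walk lies in $\ell+1$ classes, so the sum of $\mu(\cP_0\cap Q)$ over the classes with start $u$ treated so far is at most $(\ell+1)W$. Hence, Rule 2 accounts for at most $\delta(\ell+1)W=W/4$ of the deleted weight.

It follows that Rule 1 has deleted walks with start $u$ of weight at least $3W/4\geq m/(16n^2)$. The number of damaged vertices is thus
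\[
O(n^{1+2\eta}/m)=O(n^{1/2+4\eta}),
\]
which is $o(n^{1-4\eta})$ because $\eta<1/16$.\hfill$\Box$

\medskip
Every vertex of $U$ has at least $m$ neighbours in $\Gamma$, so each undamaged vertex is the start of a path in $\cP$. By the claim, $\cP$ is non-empty. Rule 1 gives (c). By Rule 3, all starts are undamaged, so any two of them are linked to at least $m-2m/3\geq N$ common ends. This gives (d).

Finally, Rule 2 and \eqref{eq:round1} show that $\mu(\cP\cap Q)\geq\delta^2\mu(Q)$ for every class $Q$ meeting $\cP$. For large $n$, we have $N\ell\eps<\delta^2$. If $Q$ is the class of an initial segment, then, since the walks in $\cP$ are good, each choice of the next vertex contributes at most $\eps\mu(Q)$ to $\mu(\cP\cap Q)$. This gives (a). If $Q$ is the class of walks from $u$ to $w$, then, for the same reason, the paths in $\cP\cap Q$ with an interior vertex in $F$ have weight at most $|F|\ell\eps\mu(Q)<\delta^2\mu(Q)$. This gives (b).
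\end{proof}

We can now find the subgraph described in the outline.

\begin{theorem}\label{thm:connect}
For every integer $M\geq p$, there is $c$ such that every non-empty graph $G_0$ with $e(G_0)\geq c\,v(G_0)^{1+60/p}$ has a non-empty bipartite subgraph $G'$ of minimum degree at least $M$ with the following property. Let $x$ and $y$ be distinct vertices of $G'$, let $F$ be a set of at most $M$ vertices and let $p\leq k\leq M$, where $k$ is even if $x$ and $y$ lie in the same part and odd otherwise. Then $G'$ contains a path of length $k$ from $x$ to $y$ with no interior vertex in $F$.
\end{theorem}

\begin{proof}
Let $N=2M+2$. By Lemma~\ref{lem:tame}, we may pass to a tame subgraph $G$ which is large enough for Lemma~\ref{lem:system}. Let $\cP$ be the resulting family and, for $0\leq i\leq\ell$, let $L_i$ be the set of vertices occurring as $x_i$ in some path $x_0\dots x_\ell$ of $\cP$. These sets need not be disjoint. Put $G'=G[L_0\cup\dots\cup L_\ell]$.

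By (a), each vertex of $L_i$ with $i<\ell$ has at least $N$ neighbours in $L_{i+1}$. By (b), each vertex of $L_\ell$ has at least $N$ neighbours in $L_{\ell-1}$. In particular, $G'$ has minimum degree at least $N$. By (d), $L_0$ lies in one part of $G$, and hence so does each $L_i$.

Suppose that $x\in L_i$ and $y\in L_j$. We build the path in stages, always choosing new vertices outside $F$ and different from $x$, $y$ and all vertices chosen before. At most $|F|+k+1<N$ vertices have to be avoided at any time.

First, walk greedily from $x$ through $L_{i+1},\dots,L_\ell$ and from $y$ through $L_{j+1},\dots,L_\ell$. This gives two disjoint paths, possibly of length zero, which end in $L_\ell$. Their total length is at most $2\ell\leq k-4\ell$ and, since $L_\ell$ lies in one part, it has the same parity as $k$. Extend the first path greedily, alternating between $L_{\ell-1}$ and $L_\ell$, until the total length is exactly $k-4\ell$. The two paths now end at distinct vertices $w_1,w_2\in L_\ell$.

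By (c), we may choose new vertices $u_1$ and $u_2$ which are linked to $w_1$ and $w_2$, respectively. By (d), we may choose a new vertex $w$ to which both $u_1$ and $u_2$ are linked. Applying (b) four times, we join $w_1$ to $u_1$, $u_1$ to $w$, $w$ to $u_2$ and $u_2$ to $w_2$ by paths of $\cP$ whose interior vertices are all new. The result is a path of length $k$ from $x$ to $y$ in $G'$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:path}]
Let $G'$ be as in Theorem~\ref{thm:connect} with $M=\max(v(H),p)$. It suffices to show that $G'$ contains $H$. Fix a bipartition of $H$ and match its parts with those of $G'$. We show, by induction on the number of vertices, that each induced subgraph $J$ of $H$ has an embedding in $G'$ which respects the parts. This is trivial if $J$ has no vertices.

If $J$ has a vertex of degree at most one, embed the rest of $J$ and use the minimum degree of $G'$ to add this vertex. Otherwise, $J$ has a path of length $p$ whose interior vertices have degree two. Delete these vertices and embed what is left. The images $x$ and $y$ of the ends of the path are distinct, and they lie in the same part exactly when $p$ is even. Theorem~\ref{thm:connect} provides a path of length $p$ from $x$ to $y$ which avoids the other vertices already used. This completes the embedding.
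\end{proof}

\section{Concluding remarks}\label{sec:concl}

We record three consequences of our results. The first concerns the compactness conjecture~\cite{ES82}, which says that the extremal number of a finite family of graphs with cycles has the same order as that of one of its members. This was recently disproved by OpenAI~\cite{OAI}, with a polynomial gap, and part (i) below limits how large such a gap can be.

For part (ii), recall that if $T$ is a tree with a proper subset $R$ of its vertices designated as roots, then $T^t$ consists of $t$ copies of $T$ glued along $R$. Its density $\rho$ is the number of edges meeting $V(T)\setminus R$ divided by $|V(T)\setminus R|$, and $T$ is balanced if every $S\subseteq V(T)\setminus R$ meets at least $\rho|S|$ edges. Bukh and Conlon~\cite{BC} conjectured that $\ex(n,T^t)=O(n^{2-1/\rho})$ for balanced $T$. Part (iii) relates to the conjecture of Kang, Kim and Liu~\cite{KKL}, which is the case $k=2$ with $1$ in place of $200$.

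\begin{corollary}
Let $C$ be the constant from Theorem~\ref{thm:main}, let $\rho>1$ and put $\rho'=1+C(\rho-1)$.
\begin{enumerate}
\item[(i)] If $\cH$ is a finite family of bipartite graphs, each containing a cycle, and $\ex(n,\cH)=O(n^{2-1/\rho})$, then $\ex(n,H)=O(n^{2-1/\rho'})$ for some $H\in\cH$.
\item[(ii)] If $T$ is a balanced rooted tree with density $\rho$ and no two roots adjacent, then $\ex(n,T^t)=O(n^{2-1/\rho'})$ for every $t$.
\item[(iii)] Let $H$ be a bipartite graph containing a cycle with $\ex(n,H)=O(n^{1+a})$, and let $H^{(k)}$ be obtained by replacing each edge of $H$ with a path of length $k$. Then $\ex(n,H^{(k)})=O(n^{1+200a/k})$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), the deletion method gives $\ex(n,\cH)=\Omega(n^{2-1/m})$, where $m=\min_{H\in\cH}m_2(H)$. Hence, $m\leq\rho$ and we may apply Theorem~\ref{thm:main}.

For (ii), we may assume that $T^t$ contains a cycle, so it suffices to show that $m_2(T^t)\leq\rho$. Let $S\subseteq V(T)\setminus R$. Applying balancedness to the other non-roots shows that $S\cup R$ spans at most $\rho|S|$ edges. Thus, a subgraph $F$ of $T^t$ with at least two roots has $e(F)\leq\rho(v(F)-2)$, while a subgraph with at most one root is a forest.

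For (iii), the maximum defining $\sigma(H^{(k)})$ is attained by a subgraph of minimum degree at least two. Any such subgraph is $F^{(k)}$ for some $F\subseteq H$, so
\[
\sigma(H^{(k)})=\frac{e(F)-v(F)+1}{ke(F)-1}\leq\frac{\sigma(H)}k\leq\frac ak.
\]
Now apply Theorem~\ref{thm:nearone}.
\end{proof}

Our results do not determine any new exponent exactly, and the constants are surely far from optimal. Some loss is unavoidable. The graph $C_4$ shows that $C\geq2$ in Theorem~\ref{thm:main}. Moreover, $\sigma(C_{2k})=1/(2k-1)$, so the graphs of Lazebnik, Ustimenko and Woldar~\cite{LUW} show that $200$ cannot be replaced by anything less than $4/3$ in Theorem~\ref{thm:nearone}, even as $\sigma(H)\to0$. In Theorem~\ref{thm:path}, the $2$-degenerate graph constructed in~\cite{OAI} shows that $60$ cannot be replaced by $1$ when $p=2$. We do not know whether it can be replaced by $1+o(1)$ as $p\to\infty$. Our argument cannot give this, since each connection uses at least four paths of length more than $1/\alpha$.

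\end{document}
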